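\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\CM}{\mathcal M}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\newcommand{\gate}{\mathfrak p}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{The size of homological eigenvalues in finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a mapping class of a compact orientable surface, or an automorphism of a free group, with stretch factor $\lambda>1$. We prove that a lift of $f$ to some finite cover has a homological eigenvalue of modulus greater than $\sqrt\lambda$. The theorems of Hadari, Liu and Hanany give modulus greater than $1$. For pseudo-Anosov maps of closed surfaces and for atoroidal automorphisms we also identify the supremum over all finite covers: it is the growth rate of $f$ as measured by affine isometric actions on Hilbert spaces.
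\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma$ be a compact connected orientable surface. A mapping class of $\Sigma$ lifts to every characteristic finite cover, and so acts on the first homology of each of them. This paper concerns how much of its entropy these linear actions can see.

Let $F$ be a finitely generated free group or an orientable surface group, let $S$ be a finite generating set, and let $f\in\Aut(F)$. Write $\rho$ for spectral radius, and set
$$\lambda(f)=\lim_{k\to\infty}\max_{s\in S}|f^k(s)|^{1/k},\qquad \sigma(f)=\sup_K\rho\big(f_*|H_1(K;\BC)\big).$$
Here $|\cdot|$ is word length and $K$ ranges over the $f$-invariant normal subgroups of finite index. Both numbers depend only on the outer class of $f$. For a mapping class, $\log\lambda(f)$ is the entropy, and $\lambda(f)$ is the largest dilatation of a pseudo-Anosov component if there is one \cite{FLP}.

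One always has $\sigma(f)\le\lambda(f)$. McMullen \cite{McM} proved that the inequality is strict for a pseudo-Anosov map with an odd-pronged interior singularity, and asked whether $\sigma(f)>1$ for every pseudo-Anosov map. This is now known in full generality.

\begin{theorem}[Hadari, Liu, Hanany]\label{known}
If $\lambda(f)>1$ then $\sigma(f)>1$.
\end{theorem}

Hadari \cite{Had} proved this for surfaces with boundary and for fully irreducible automorphisms, and Liu \cite{Liu} independently proved it for all compact surfaces. Hanany \cite[Theorem 1.4]{Han} recently deduced the remaining cases for free groups. We know of no earlier general lower bound for $\sigma(f)$ that grows with $\lambda(f)$. We show that some finite cover always sees more than half of the entropy.

\begin{theorem}\label{surfaces}
Let $f$ be a mapping class of $\Sigma$ with $\lambda(f)>1$. There is a finite regular cover $\Sigma'\to\Sigma$ and a lift $f'$ of $f$ whose action on $H_1(\Sigma';\BC)$ has an eigenvalue of modulus greater than $\sqrt{\lambda(f)}$.
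\end{theorem}

\begin{theorem}\label{free}
Let $f\in\Aut(F_n)$ with $\lambda(f)>1$. There is a characteristic subgroup $K$ of finite index such that the action of $f$ on $H_1(K;\BC)$ has an eigenvalue of modulus greater than $\sqrt{\lambda(f)}$.
\end{theorem}

When the mapping torus is word hyperbolic we can say what $\sigma(f)$ is. The \emph{Hilbert length} $|g|_{\mathcal H}$ of $g\in F$ is the supremum of $\|g\cdot0\|$ over all affine isometric actions of $F$ on Hilbert spaces in which $\|s\cdot 0\|\le1$ for all $s\in S$. Put
$$\eta(f)=\lim_{k\to\infty}\max_{s\in S}|f^k(s)|_{\mathcal H}^{1/k}.$$
By submultiplicativity the limit exists and is also the infimum. The definition involves no finite covers, and the actions need not be compatible with $f$.

\begin{theorem}\label{exact}
If $f$ is a pseudo-Anosov mapping class of a closed surface of genus at least two, or an atoroidal automorphism of a free group, then $\sigma(f)=\eta(f)$.
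\end{theorem}

All three results come from one spectral radius formula. For a group $G$ and $A\in M_m(\BC[G])$, define
$$\|A\|=\sup_\pi\|\pi(A)\|,\qquad r(A)=\sup_\pi\rho(\pi(A)),\qquad r^*(A)=\lim_{k\to\infty}\|A^k\|^{1/k},$$
where $\pi$ ranges over the finite dimensional unitary representations with finite image. Clearly $r(A)\le r^*(A)$.

\begin{theorem}\label{formula}
Let $G$ be a hyperbolic group acting properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex, and let $t:G\to\BZ$ be a surjective homomorphism. If $A\in M_m(\BC[G])$ is supported on $t^{-1}(1)$, then $r(A)=r^*(A)$.
\end{theorem}

\begin{remark}
In the pseudo-Anosov and fully irreducible cases Hadari's covers are solvable. We make no such claim for ours. When the mapping torus is not word hyperbolic, as for surfaces with boundary, we prove $\sqrt{\lambda(f)}<\sigma(f)\le\eta(f)$ for $\lambda(f)>1$, but not the equality $\sigma(f)=\eta(f)$. We also do not know whether the exponent $1/2$ can be replaced by a larger one that is independent of $f$.
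\end{remark}

\subsection{Strategy and organization of the proof}
Section \ref{magnus} recalls the Magnus matrix $A$ of a graph map. The number $r(A)$ bounds $\sigma$ from below. The number $r^*(A)$ is much easier to estimate, since a different representation may be used for each power $A^k$. To prove Theorem \ref{formula} we must turn expansion that lasts for $k$ steps into an eigenvalue.

In Section \ref{transition} we cut the paths that contribute to $A^{nk}$ at every $k$-th step. This replaces $A^k$ by a matrix $\CM$ whose size does not depend on $k$. In Section \ref{closing} we show that pieces of length $k$, carrying unrelated representations, can be joined into a cycle inside a single finite cover. The loss at each joint is polynomial in $k$. This bounds the joint spectral radius of the specializations of $\CM$ in terms of $r(A)$. Section \ref{proofs} proves that $r^*(A)>\sqrt\lambda$ for suitable train track maps, reduces the general case to a hyperbolic one, and completes the proofs.

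Several ideas are borrowed. Isolating an extremal family of closed orbits in a trace by means of a cohomology class is the method of Hadari \cite{Had} and Liu \cite{Liu}, and the use of virtual specialness for this problem is Liu's. Cutting walls at random is a probabilistic form of Haagerup's positive definite kernels \cite{Haa}. The use of Markov's inequality was suggested by the polynomial method of \cite{CGTV}. Dehn fillings of free-by-cyclic groups were used to construct finite quotients in \cite{DHKT}.

\section{The Magnus matrix and its finite specializations}\label{magnus}

\subsection{Elementary properties of $\sigma$}

\begin{lemma}\label{basic}
Let $F$ and $f$ be as in the introduction.
\begin{enumerate}
\item The supremum defining $\sigma(f)$ may be taken over characteristic subgroups. It depends only on the outer class of $f$, and $\sigma(f^j)=\sigma(f)^j$ for $j\ge1$.
\item If $f'$ is induced by $f$ on a finitely generated invariant subgroup or on a quotient, then $\sigma(f')\le\sigma(f)$.
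\item $\sigma(f)\le\eta(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every finite index subgroup $K$ contains a characteristic one $K'$ of finite index, and $H_1(K';\BC)\to H_1(K;\BC)$ is onto. Inner automorphisms act on $H_1(K';\BC)$ through a finite group normalized by $f_*$, so they do not affect the growth of the powers of $f_*$.

(2) For a quotient, pull subgroups back to $F$. For a subgroup, let $K'\le F$ be finitely generated and invariant. By the theorems of Hall and Scott \cite{Hall,Sco}, $K'$ is a retract of a finite index subgroup $K\le F$. Some power of $f$ preserves $K$, and $H_1(K';\BC)$ injects into $H_1(K;\BC)$.

(3) Let $h:K\to\BC$ be a homomorphism with $h\circ f=zh$ and $h(g)\ne0$. Induce the translation action given by $h$ from $K$ to $F$. In the resulting action on $\BC^{F/K}$, the element $f^k(g)$ moves the origin by at least $|z|^k|h(g)|$.
\end{proof}

\subsection{The Magnus matrix}\label{setup}
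Let $\varphi:\Gamma\to\Gamma$ be a homotopy equivalence of a finite connected graph, taking vertices to vertices and edges to edge paths. Let $N\lhd\pi_1\Gamma$ be $\varphi_*$-invariant, and let $\Gamma_N$ be the cover with deck group $F=\pi_1\Gamma/N$. A lift $\widetilde\varphi$ to $\Gamma_N$ satisfies $\widetilde\varphi(gx)=f(g)\widetilde\varphi(x)$ for some $f\in\Aut(F)$. Let
$$G=F\rtimes\langle\tau\rangle,\qquad \tau^{-1}g\tau=f(g),$$
and define $t:G\to\BZ$ by $t(F)=0$ and $t(\tau)=1$.

Choose lifts $e_1,\dots,e_m$ of the edges of $\Gamma$. Define $A_k\in M_m(\BZ[F])$ by the equation of $1$-chains $\widetilde\varphi^k(e_i)=\sum_j(A_k)_{ij}e_j$. Then $A_{k+1}=f(A_k)A_1$. The \emph{Magnus matrix} is $A=\tau A_1$. It is supported on $t^{-1}(1)$, and $A^k=\tau^kA_k$.

Every finite image representation of $F$ factors through a characteristic finite quotient, so it is contained in the restriction of a finite image representation of $G$. Thus $\|A^k\|$ is the supremum of $\|\pi(A_k)\|$ over the finite image unitary representations $\pi$ of $F$.

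\begin{lemma}[The specialization lemma]\label{special}
Assume that $\Gamma$ is not a tree. Then $r(A)\le\sigma(\varphi_*)$. Suppose moreover that $\Gamma$ is a spine of the complement of a finite set in a closed surface $\Sigma$ of positive genus, that $\varphi$ is induced by a homeomorphism preserving this set, and that $F=\pi_1\Sigma$. Then $r(A)\le\sigma(f)$.
\end{lemma}

\begin{proof}
Let $\pi$ be a finite image representation of $G$, and let $j$ be the order of $\pi(\tau)$. Let $\Gamma'$ be the quotient of $\Gamma_N$ by $F\cap\ker\pi$, and let $\varphi'$ be the induced map. The action of $(\varphi')^j$ on $C_1(\Gamma';\BC)$ is given by $A_j$ in the regular representation of the deck group. So its eigenvalues include those of $\pi(A_j)=\pi(A)^j$.

The quotient $C_1/H_1$ embeds in $C_0$, where the powers of $\varphi'$ are bounded. Hence every eigenvalue of modulus greater than $1$ occurs on $H_1(\Gamma';\BC)$. This proves the first claim, since $\sigma\ge1$. In the surface case $\Gamma'$ lies in a finite cover $\Sigma'$ of $\Sigma$. The kernel of $H_1(\Gamma')\to H_1(\Sigma')$ is spanned by loops around the punctures, which are permuted up to sign. So these eigenvalues occur on $H_1(\Sigma';\BC)$.
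\end{proof}

\section{Junctions and the transition matrix}\label{transition}

Throughout this section and the next, $G$, $t$ and $A$ are as in Theorem \ref{formula}, and $F=\ker t$. We write $A^k(g)\in M_m(\BC)$ for the coefficient of $g$ in $A^k$. By the theorems of Agol and Haglund--Wise \cite{Agol,HW}, every quasiconvex subgroup of $G$ is separable. In particular $G$ is residually finite.

\subsection{Gates and flow paths}
Let $X$ be the vertex set of the cube complex, with the edge path metric $d$ and a base point $o$. The distance $d(u,v)$ is the number of walls (hyperplanes) separating $u$ from $v$. The interval $I(u,v)$ is the union of the geodesics from $u$ to $v$. Intervals, half-spaces and carriers of walls are convex. The stabilizer of a wall acts cocompactly on its carrier, and so is quasiconvex.

For a convex set $Z$, the \emph{gate} $\gate_Z(u)$ is the unique point of $Z$ nearest to $u$. We use the following standard facts. The gate map is $1$-Lipschitz. A wall separates $u$ from $\gate_Z(u)$ exactly when it separates $u$ from $Z$. Two points have the same gate exactly when no wall crossing $Z$ separates them. If a convex set $Z'$ meets $Z$ then $\gate_Z(Z')=Z\cap Z'$. If $I(u,v)$ meets $Z$ then $I(u,v)\cap Z=I(\gate_Z(u),\gate_Z(v))$.

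By hyperbolicity there is $\delta\ge1$ such that geodesics with the same endpoints are $\delta$-close, and such that the following holds for every convex set $Z$.
\begin{itemize}
\item[(H)] If $d(\gate_Z(u),\gate_Z(v))>\delta$, then every geodesic from $u$ to $v$ passes within $\delta$ of both gates.
\end{itemize}
In particular, a convex set at distance greater than $\delta$ from $Z$ has gate image of diameter at most $\delta$.

A \emph{flow path} is a sequence $(x_i)$ in $G$, indexed by an interval of integers, with $t(x_i)=i$ and $A(x_i^{-1}x_{i+1})\ne0$. The \emph{weight} of a finite flow path is the ordered product of these matrices. Thus $A^k(x^{-1}y)$ is the total weight of the flow paths of length $k$ from $x$ to $y$. Since $|t(g)|$ is bounded by an affine function of $d(o,go)$, the sequences $(x_io)$ are uniform quasigeodesics. Fix $D$ so that each finite one is within Hausdorff distance $D$ of every geodesic joining its endpoints.

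If there is a flow path from $1$ to $x$, and $0\le i\le t(x)$, define the \emph{slice}
$$\CS_i(x)=\{g\in G: t(g)=i,\ d(go,I(o,xo))\le D\}.$$
Every flow path from $1$ to $x$ passes through this slice. If $g\in\CS_i(x)$, then $go$ is within $2D$ of some point $x_{i'}o$ of such a path, and this bounds $|i-i'|$. Hence there is a finite set $E_0\subset F$ containing $g^{-1}g'$ whenever $g$ and $g'$ lie in a common slice.

\subsection{Junctions}
Let $Q$ be the convex hull of the ball of radius $R$ about $o$. It is a finite set. A \emph{type} is a pair $s=(a,b)\in Q\times Q$ with
$$d(o,a)\ge R,\qquad d(o,b)\ge R,\qquad d(o,I(a,b))\le D.$$
Note that $d(a,b)\ge 2R-2D$. We fix $R$ so large that the following hold for every type.
\begin{itemize}
\item[(Q1)] $Q$ contains the $D$-neighborhood of $E_0o$.
\item[(Q2)] If $\gate_Q(u)$ and $\gate_Q(v)$ are within $2\delta$ of $a$ and $b$ respectively, then every geodesic from $u$ to $v$ meets $Q$.
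\item[(Q3)] Some wall $W_s$ separating $a$ from $b$ has its carrier at distance greater than $3\delta$ from both.
\end{itemize}
For (Q2), such a geodesic passes within $3\delta$ of $a$ and of $b$ by (H), so its distance from $o$ is bounded independently of $R$. For (Q3), the number of carriers that come within $3\delta$ of $a$ or $b$ is bounded independently of $R$. Put
$$w(s)=\#\{e\in E_0:d(eo,I(a,b))\le D\}\ge1.$$

From now on $k$ is a large integer.

\begin{definition}
A \emph{junction} is a pair $J=(g,s)$, where $g\in G$ and $s=(a,b)$ is a type. Its \emph{time} is $t(J)=t(g)$ and its \emph{center} is $o_J=go$. We write $Q_J$, $a_J$, $b_J$, $W_J$ for the translates of $Q$, $a$, $b$, $W_s$ by $g$. We write $J\to J'$ if
$$t(J')=t(J)+k,\qquad \gate_{Q_{J'}}(a_J)=a_{J'},\qquad \gate_{Q_J}(b_{J'})=b_J.$$
\end{definition}

\begin{lemma}[The coding lemma]\label{coding}
For all sufficiently large $k$ the following holds. Let $n\ge2$ and suppose there is a flow path of length $nk$ from $1$ to $x$. Consider the sequences $J_1\to\dots\to J_{n-1}$, with $J_i=(g_i,s_i)$, such that
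$$t(J_1)=k,\qquad a_{J_1}=\gate_{Q_{J_1}}(o),\qquad b_{J_{n-1}}=\gate_{Q_{J_{n-1}}}(xo).$$
The map $(J_i)\mapsto(g_i)$ is a bijection from these sequences to $\prod_{i=1}^{n-1}\CS_{ik}(x)$, and $w(s_i)=|\CS_{ik}(x)|$.
\end{lemma}

\begin{proof}
Let $I=I(o,xo)$. Call $J=(g,s)$ \emph{adapted} if $a_J$ and $b_J$ are the gates of $o$ and $xo$ on $Q_J$. In that case $I$ meets $Q_J$ by (Q2), so $I\cap Q_J=I(a_J,b_J)$. If $t(J)=ik$, it follows that $g\in\CS_{ik}(x)$, and (Q1) gives $w(s)=|\CS_{ik}(x)|$.

Conversely, let $g\in\CS_{ik}(x)$ with $0<i<n$. Then $I$ meets $gQ$, and $o$ and $xo$ lie outside $gQ$ because $k$ is large. Their gates are therefore at distance at least $R$ from $go$, and determine a type. So the adapted junctions of time $ik$ correspond to the elements of $\CS_{ik}(x)$. It remains to show that a sequence of junctions at the times $k,\dots,(n-1)k$ is as in the statement if and only if all its terms are adapted.

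Suppose that $t(J')=t(J)+k$, that $a_J=\gate_{Q_J}(o)$, and that some point of $Q_{J'}$ has its gate on $Q_J$ within $\delta$ of $b_J$. We claim that
\begin{equation}\label{gates}
\gate_{Q_{J'}}(o)=\gate_{Q_{J'}}(a_J).
\end{equation}
If not, some wall crossing $Q_{J'}$ separates $o$ from $a_J$, hence from $Q_J$. Its half-space containing $o$ is convex, misses $Q_J$, and contains a point $v\in Q_{J'}$. Since $Q_{J'}$ is far from $Q_J$, the gate of $v$ is within $2\delta$ of $b_J$. This contradicts (Q2). There is a symmetric claim for $xo$.

For a sequence as in the statement, these claims show by induction from each end that all terms are adapted. Now suppose that all terms are adapted, and take $y\in I\cap Q_{J_{i+1}}$. It is within $\delta$ of a geodesic from $o$ to $xo$ through $b_{J_i}$. The part of this geodesic before $b_{J_i}$ stays within a distance independent of $k$ of the first $ik$ steps of the flow path. Comparing times, $y$ is within $\delta$ of the part after $b_{J_i}$, all of which has gate $b_{J_i}$. So \eqref{gates} applies to $J_i,J_{i+1}$. Together with its symmetric version it gives $J_i\to J_{i+1}$.
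\end{proof}

\subsection{The transition matrix}
Let $E$ be a finite set with $E_0\subset E\subset F$. It will be chosen in Lemma \ref{close}, independently of $k$. For $t(g)=k$ put
$$M(g)=\big(A^k(e^{-1}ge')\big)_{e,e'\in E}\in M_{m|E|}(\BC).$$
This vanishes unless $d(o,go)=O(k)$. The \emph{transition matrix} $\CM$ is the matrix over $\BC[G]$ with one block for each pair of types,
$$\CM_{s,s'}=\frac1{w(s)}\sum_{g:\,(1,s)\to(g,s')}M(g)\,g.$$
Its size does not depend on $k$.

\begin{corollary}\label{factor}
For large $k$ and every invertible complex matrix $\Phi$ of the same size as $\CM$, we have $r^*(A)^k\le\|\Phi\CM\Phi^{-1}\|$.
\end{corollary}

\begin{proof}
Define a block row $U$ and a block column $V$, indexed by types $s=(a,b)$, by
$$U_s=\sum_{\gate_{gQ}(o)=ga}\big(A^k(ge)\big)_{e\in E}\,g,\qquad
V_s=\frac1{w(s)}\sum_{\gate_Q(go)=b}\big(A^k(e^{-1}g)\big)_{e\in E}\,g,$$
where $t(g)=k$ in both sums. The coefficient of $x$ in $U\CM^{n-2}V$ is a sum over the sequences of Lemma \ref{coding}. Each contributes $\prod_iw(s_i)^{-1}$ times the total weight of the flow paths from $1$ to $x$ that meet every $g_iE$. If there are any flow paths from $1$ to $x$, they all meet these sets, since $\CS_{ik}(x)\subset g_iE$. The lemma therefore gives $A^{nk}=U\CM^{n-2}V$. Take norms and $n$-th roots.
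\end{proof}

\section{Closing up in finite covers}\label{closing}

\subsection{The closing lemma}

\begin{definition}
Let $\ell>0$. An \emph{$\ell$-network} consists of a finite set of \emph{sites} $j$, each with a type $s_j=(a_j,b_j)$ and two \emph{ports} $j^-$ and $j^+$, and a set $B(p,q)\subset G$, possibly empty, for each ordered pair of ports. Writing $\Omega(j^-)=\gate_Q^{-1}(a_j)$ and $\Omega(j^+)=\gate_Q^{-1}(b_j)$, we require the following.
\begin{itemize}
\item[(N1)] $B(p,p)$ is a quasiconvex subgroup, $B(q,p)=B(p,q)^{-1}$, and $B(p,q)B(q,q')\subset B(p,q')$.
\item[(N2)] If $g\in B(p,q)$ and $(g,q)\ne(1,p)$, then $d(o,go)\ge\ell$ and $gQ$ meets $\Omega(p)$.
\item[(N3)] If $g\in B(p,q)$ and $0<t(g)<3k$, then $t(g)=k$, $p$ is a $+$ port, and $q$ is a $-$ port.
\end{itemize}
Given complex numbers $z_j$ of modulus one, let $T_z$ be the complex matrix with blocks
$$T_z(j,j')=z_j\sum_{g\in B(j^+,j'^-),\ t(g)=k}M(g).$$
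\end{definition}

\begin{lemma}[The closing lemma]\label{close}
One can choose $\ell$ and $E$, independently of $k$, so that $\rho(T_z)\le r(A)^k$ for every $\ell$-network and every $z$.
\end{lemma}

\begin{proof}
We may assume that any two sites are linked by a sequence of nonempty sets $B(p,q)$, since otherwise $T_z$ is a direct sum.

\smallskip
\noindent\emph{Step 1: a forest.}
Give each site a third port $j^0$, and let $\Omega(j^0)$ be the carrier of $W_{s_j}$. Let $B(j^0,j^0)$ be a finite index subgroup of the stabilizer of this wall that preserves its sides, and whose nontrivial elements move $o$ by at least $\ell'$. The number $\ell'\ge\ell$ is chosen below. All other sets $B(p,q)$ involving $j^0$ are empty. Conditions (N1) and (N2) still hold.

A \emph{node} is a pair $(g,j)$, where $g\in G$ and $j$ is a site. We give it the notation of the junction $(g,s_j)$. A \emph{block} is a class of pairs $(g,p)$, with $p$ a port, under the equivalence relation $(g,p)\sim(g',q)$ if $g^{-1}g'\in B(p,q)$. Form the bipartite graph in which each pair $(g,p)$ is an edge joining its node to its block. The group $G$ acts on this graph on the left.

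A \emph{chain} is an immersed path in this graph, read as a sequence of nodes. A \emph{step} is the passage from one node to the next. A step is \emph{regular} if it leaves by a $+$ port, arrives by a $-$ port, and increases time by exactly $k$.

Let $J',J,J''$ be consecutive nodes of a chain, with $J=(g,j)$. By (N2), $Q_{J'}$ and $Q_{J''}$ meet two different sets among $g\Omega(j^-)$, $g\Omega(j^+)$ and $g\Omega(j^0)$. By (Q3), the gate images of these three sets in $Q_J$ are pairwise more than $3\delta$ apart. If $\ell$ is large, the gate images of $Q_{J'}$ and $Q_{J''}$ have diameter at most $\delta$. So by (H), geodesics from $o_{J'}$ to $o_{J''}$ pass within $\delta$ of $Q_J$.

Thus the broken geodesic through the centers of a chain has sides of length at least $\ell$, and Gromov products at most $\operatorname{diam}Q+\delta$ at its corners. By the local-to-global principle it is a quasigeodesic once $\ell$ is large, with constants independent of $\ell$, $k$ and the network. We fix $\ell$ large enough for this and for the following consequences of it and of the Morse lemma.

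\begin{itemize}
\item[(a)] The graph is a forest.
\item[(b)] If a chain leaves $J$ by its $+$ port, then $Q_{J'}$ lies on the same side of $W_J$ as $b_J$ for every later node $J'$. The same holds for the $-$ port and $a_J$.
\item[(c)] There is $C_0$, independent of $k$ and the network, with the following property. Suppose that a chain and a flow path begin within distance $c$ of each other and end within distance $c$ of each other. After discarding at each end a number of nodes bounded in terms of $c$, all centers lie within $C_0$ of the flow path, and every step from $J$ to $J'$ is \emph{forward}, meaning that
$$t(J')-t(J)\ge d(o_J,o_{J'})/C_0.$$
If both are bi-infinite, with the same initial and terminal points at infinity, nothing need be discarded.
\end{itemize}

For (b), a geodesic from the center of the node after $J$ to a point $y\in Q_{J'}$ stays far from $Q_J$. By (H), the gate of $y$ is then within $2\delta$ of $b_J$, and (Q3) applies. For (c), the two quasigeodesics fellow travel away from their ends. The centers are far apart, so they occur along the flow path in their given order, and time increases linearly along a flow path.

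Choose $E\supset E_0$ so that $x_{t(g)}\in gE$ whenever $go$ lies within $C_0$ of a bi-infinite flow path $(x_io)$. Take $\ell'\ge3kC_0$. By this choice and (N3), a forward step either is regular or increases time by at least $3k$.

\smallskip
\noindent\emph{Step 2: a finite cover and a cohomology class.}
Fix a component $\CT$ of the forest and let $L$ be its stabilizer. For each site $j$, the nodes of $\CT$ at that site form one orbit $L(g_j,j)$. Let $Y$ be the set of centers of the nodes of $\CT$.

Each nonempty $B(p,q)$ is a coset of $B(p,p)$. So the centers of the nodes adjacent to a block form a quasiconvex set, uniformly over all blocks. Since chains are quasigeodesics, $Y$ is quasiconvex. Hence $L$ is quasiconvex, and so separable. The walls $W_J$, for $J\in\CT$, lie in a bounded neighborhood of $Y$.

The elements $\gamma$ for which $d(\gamma Y,Y)$ is below a given bound form finitely many double cosets of $L$. So there is a finite index subgroup $G'\ge L$ such that the sets $\gamma Y$, for $\gamma\in G'/L$, are as far apart as we wish. Call the corresponding trees $\gamma\CT$ \emph{sheets}. The constants $c,c',c''$ below depend on the network but not on $G'$.

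A block made of $j^0$ ports determines a wall, namely $W_J$ for any adjacent node $J$. Its positive side is the one containing $b_J$. For $u,v\in X$, let $\alpha_j(u,v)$ be the signed number of such blocks, over all sheets, whose walls separate $u$ from $v$. The sign is positive when $v$ is on the positive side. This is a $G'$-invariant additive cocycle, so $\alpha_j(\gamma)=\alpha_j(u,\gamma u)$ defines a homomorphism $G'\to\BZ$ independent of $u$. Put $\alpha=\sum_j\alpha_j$.

Consider a step from $J$ to $J'$ in a sheet. Walls of other sheets are too far away to separate $a_J$ from $a_{J'}$. Now take a block of $0$ ports in the same sheet that is adjacent to neither $J$ nor $J'$. The paths from it to $J$ and to $J'$ begin with the same node, and leave that node by the same port. By (b), its wall does not separate $a_J$ from $a_{J'}$. Hence $|\alpha(a_J,a_{J'})|\le2$.

If the step is regular and $J$ has site $j$, then (b) shows that $\alpha_j(a_J,a_{J'})=1$ and that the other $\alpha_{j'}(a_J,a_{J'})$ vanish. Consequently every forward step satisfies
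\begin{equation}\label{step}
\alpha(a_J,a_{J'})\le\frac{t(J')-t(J)}k,\quad\text{with equality if and only if it is regular.}
\end{equation}

\smallskip
\noindent\emph{Step 3: the extremal closed orbits.}
Let $(x_i)$ be a bi-infinite flow path with $x_{i+nk}=\gamma x_i$, where $\gamma\in G'$ and $n\ge1$. We claim that if $\alpha(\gamma)=n$, then $\gamma$ preserves a sheet and translates along a chain of regular steps in it.

Choose $c$ so that a step of a flow path that crosses a wall of a sheet has both ends within $c$ of the centers of that sheet. To each sheet associate the smallest interval containing all $i$ for which $x_io$ is within $c$ of its centers. By quasiconvexity, the flow path stays within some distance $c'$ of these centers throughout the interval. So the intervals of different sheets are separated by gaps, which we can make as long as we wish by the choice of $G'$. The gaps contribute nothing to $\alpha$.

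If an interval $[i,i']$ is bounded, join nodes near $x_io$ and $x_{i'}o$ by a chain. Then (c) and \eqref{step} give
$$\alpha(x_io,x_{i'}o)\le(i'-i)/k+c''.$$
We choose $G'$ so that all gaps are longer than $kc''$. If every interval were bounded or empty, summing over a period would give $\alpha(\gamma)<n$.

So some interval is unbounded. It meets its own translate by $nk$, and hence $\gamma$ preserves its sheet. If $\gamma$ fixed a vertex of this tree, a node $J$ would be a bounded number of steps from all the nodes $\gamma^iJ$, and $\alpha(\gamma)$ would be zero. Thus $\gamma$ has an axis. All steps of the axis are forward by (c), and then regular by \eqref{step}. This proves the claim.

This chain has $n$ steps in each period. It is unique, because an axis of $\gamma$ in any sheet lies within $C_0$ of the flow path, and sheets are far apart. The flow path meets $gE$ for every node $(g,j)$ of the chain.

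\smallskip
\noindent\emph{Step 4: traces.}
Let $\pi_z$ be the representation of $G$ induced from the character $\chi_z=\prod_jz_j^{\alpha_j}$ of $G'$. It has finite image when the $z_j$ are roots of unity. By continuity, for all $z$,
\begin{equation}\label{tracebound}
|\Tr\pi_z(A)^{nk}|\le m[G:G']\,r(A)^{nk}.
\end{equation}
This trace is a sum over the $G'$-orbits of flow paths of length $nk$ from some $x$ to $\gamma x$, with $\gamma\in G'$. Each contributes $\chi_z(\gamma)$ times the trace of its weight. Replace $z$ by $\zeta z$, multiply by $\zeta^{-n}$, and average over the unit circle. This shows that the sum of the terms with $\alpha(\gamma)=n$ obeys the same bound.

By Step 3, each such path follows a unique periodic chain of regular steps. Shifting the starting point does not change a term. So the sum is $k$ times the sum over the paths that start at the time of a node.

We can move that node to $(g_{j_0},j_0)$ by a unique element of $G'$. The chain is then specified by sites $j_0,\dots,j_n=j_0$ and elements $h_i\in B(j_{i-1}^+,j_i^-)$ with $t(h_i)=k$. Conversely, by Step 2, any such data define a chain whose period $\gamma\in L$ has $\alpha(\gamma)=n$ and $\chi_z(\gamma)=z_{j_0}\cdots z_{j_{n-1}}$. The traces of the weights of the periodic flow paths following this chain add up to $\Tr\big(M(h_1)\cdots M(h_n)\big)$.

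Hence $k|\Tr T_z^n|$ is at most the right side of \eqref{tracebound}, for every $n$. Since $\rho(T_z)=\limsup_n|\Tr T_z^n|^{1/n}$, the lemma follows.
\end{proof}

\subsection{The random cutting lemma}
Fix $\ell$ and $E$ as in Lemma \ref{close}, and let $\nu$ be the number of walls crossing $Q$. A \emph{coefficient} is a function $\psi(g)=\langle\pi(g)\xi,\xi'\rangle$, where $\pi$ is a finite image unitary representation of $G$ and $\xi,\xi'$ are unit vectors.

Let $s=(a,b)$ and $s'=(a',b')$ be types, let $\psi$ be a coefficient, and let $\varepsilon\in[0,1]$. Define $P(s,s',\psi,\varepsilon)$ to be the complex matrix of the same size as $\CM$ whose $(s,s')$ block is
$$\varepsilon^{2\nu}\sum_{g:\,(1,s)\to(g,s')}(1-\varepsilon)^{d(a,ga')+d(b,gb')}\,\psi(g)\,M(g)$$
and whose other blocks vanish.

\begin{lemma}[The random cutting lemma]\label{cut}
There is $C_1$ such that, for all large $k$, every product of $n$ matrices of this form has spectral radius at most $(C_1r(A)^k)^n$.
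\end{lemma}

\begin{proof}
The product is nilpotent unless the types match cyclically. So let the factors be $P_i=P(s_i,s_{i+1},\psi_i,\varepsilon_i)$, with $s_i=(a_i,b_i)$ and $i\in\BZ/n$.

Fix, independently of $k$, a finite index normal subgroup $G_0$ whose nontrivial elements move $o$ by at least $\ell$. Choose a finite index subgroup $G_1\le G_0$, normal in $G$, such that:
\begin{itemize}
\item $t(G_1)\subset4k\BZ$, and every $\psi_i$ factors through $\Lambda=G/G_1$;
\item the finitely many walls separating two points of $Q\cup\bigcup_{M(g)\ne0}gQ$ lie in distinct $G_1$-orbits.
\end{itemize}
The second condition can be met because wall stabilizers are separable. By normality it also holds for every translate of this set of walls. Let $\Lambda_0$ and $\Lambda_k$ be the subsets of $\Lambda$ on which $t\equiv0$ and $t\equiv k$ modulo $4k$. They have the same cardinality $h$.

We have $\psi_i(x^{-1}y)=\langle\pi(y)\xi,\pi(x)\xi'\rangle$ for suitable $\pi,\xi,\xi'$. By Grothendieck's inequality \cite{Pis}, a finite matrix of inner products of unit vectors is twice a convex combination of matrices $(u(x)v(y))$ with $|u|=|v|=1$. So there is a random pair of functions $u_i,v_i:\Lambda\to S^1$ with
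$$\mathbb E\big[u_i(x)v_i(y)\big]=\tfrac12\psi_i(x^{-1}y).$$

For each $i$ make the following random choices, all independently:
\begin{itemize}
\item the pair $(u_i,v_i)$;
\item two sets of walls $\CC_i^-$ and $\CC_i^+$, each containing each $G_1$-orbit of walls independently with probability $\varepsilon_i$;
\item two cosets of $G_0$, chosen uniformly;
\item a bijection $\beta_i:\Lambda_k\to\Lambda_0$, chosen uniformly.
\end{itemize}
A \emph{cluster} of $\CC_i^\pm$ is a maximal set of vertices no two of which are separated by a wall of $\CC_i^\pm$. Clusters are convex and form a $G_1$-invariant partition of $X$. So the stabilizer in $G_1$ of a cluster acts cocompactly on it, and is quasiconvex.

An \emph{entrance of layer $i$} is an element $x$ of the first coset such that $t(x)\equiv0\pmod{4k}$ and all walls crossing $xQ$ lie in $\CC_i^+$. Its \emph{label} is the pair consisting of the $\CC_i^-$ cluster of $xa_i$ and the $\CC_i^+$ cluster of $xb_i$. An \emph{exit of layer $i$} is an element $y$ of the second coset such that $t(y)\equiv k\pmod{4k}$ and all walls crossing $yQ$ lie in $\CC_i^-$. Its label consists of the $\CC_i^-$ cluster of $ya_{i+1}$ and the $\CC_i^+$ cluster of $yb_{i+1}$. Being an entrance or an exit depends only on the image in $\Lambda$.

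We now build a network. Its sites are the triples $j=(i,y,x)$, where $y\in\Lambda_k$ is an exit of layer $i-1$ and $x=\beta_i(y)$ is an entrance of layer $i$. This site has type $s_i$, and $z_j=v_{i-1}(y)u_i(x)$. The port $j^-$ has position $y$ in layer $i-1$, and the port $j^+$ has position $x$ in layer $i$.

For ports in different layers, $B(p,q)$ is empty. For ports in the same layer, lift the position of $p$ to $\tilde x\in G$. Let $B(p,q)$ consist of those $g$ for which $\tilde xg$ lifts the position of $q$ and has the same label as $\tilde x$. This does not depend on the lift.

The group $B(p,p)$ is conjugate to the intersection of two cluster stabilizers, so it is quasiconvex. The rest of (N1) is clear, and (N3) follows from the congruences modulo $4k$. For (N2), let $g\in B(p,q)$ with $(g,q)\ne(1,p)$. Either $g$ is a nontrivial element of $G_0$, or $|t(g)|\ge k$. In both cases $d(o,go)\ge\ell$, as $k$ is large. If $p$ is a $+$ port of layer $i$, all walls crossing $\tilde xQ$ lie in $\CC_i^+$. So the whole $\CC_i^+$ cluster of $\tilde xb_i$ has gate $\tilde xb_i$ on $\tilde xQ$, and this cluster meets $\tilde xgQ$. The argument for a $-$ port uses $\CC_i^-$ in the same way.

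Let $T_i$ be the part of $T_z$ leading from sites of index $i$ to sites of index $i+1$. By the closing lemma,
$$|\Tr(T_1\cdots T_n)|\le hm|E|\,r(A)^{kn}.$$
This trace is a sum over $x_i\in\Lambda_0$ and $g_i\in t^{-1}(k)$. The summand is
$$\Tr\big(M(g_1)\cdots M(g_n)\big)\prod_iu_i(x_i)v_i(x_ig_i).$$
It is present exactly when, for every $i$, we have $\beta_{i+1}(x_ig_i)=x_{i+1}$, and $\tilde x_i$ and $\tilde x_ig_i$ are an entrance and an exit of layer $i$ with the same label.

For a given $i$, the condition on $\beta_{i+1}$ has probability $1/h$, and the conditions on cosets have probability $[G:G_0]^{-2}$. The set $\CC_i^-$ must contain the $\nu$ walls crossing $\tilde x_ig_iQ$, and none of the walls separating $\tilde x_ia_i$ from $\tilde x_ig_ia_{i+1}$. These demands are consistent exactly when $\gate_{g_iQ}(a_i)=g_ia_{i+1}$. When they are, and $M(g_i)\neq0$, they are met with probability $\varepsilon_i^\nu(1-\varepsilon_i)^{d(a_i,g_ia_{i+1})}$. The demands on $\CC_i^+$ are symmetric.

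Summing over the $x_i$ cancels the factors $1/h$. With $C_1=2[G:G_0]^2$ we obtain
$$|\Tr(P_1\cdots P_n)|=C_1^n\,\big|\mathbb E\Tr(T_1\cdots T_n)\big|\le hm|E|\,\big(C_1r(A)^k\big)^n.$$
The same $G_1$, and so the same $h$, serves for every power of $P_1\cdots P_n$. Applying the inequality to these powers proves the lemma.
\end{proof}

\section{Proofs of the theorems}\label{proofs}

\subsection{Lemmas}
By an \emph{expanding train track map} with stretch factor $\lambda>1$ we mean a map $\varphi:\Gamma\to\Gamma$ as in Section \ref{setup}, together with positive edge lengths, such that each path $\varphi^k(e)$ is immersed and is $\lambda^k$ times as long as $e$. A \emph{leaf segment} is a subpath of some $\varphi^k(e)$, traversed in either direction.

By the bounded cancellation lemma \cite{Coo} and a geometric series, there is a constant $\kappa$ with the following property. If a leaf segment lies in an immersed path or loop, then tightening the image under $\varphi^k$ removes at most $\kappa\lambda^k$ from each end of the image of the segment.

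We will use the following condition on an invariant normal subgroup $N\lhd\pi_1\Gamma$.
\begin{itemize}
\item[$(*)$] For some $l$, no nontrivial immersed edge path that is a concatenation of leaf segments, all but the first and last of length at least $l$, lifts to a closed path in $\Gamma_N$.
\end{itemize}

\subsubsection{The coiling lemma}

\begin{lemma}[The coiling lemma]\label{coil}
Let $\varphi$ be an expanding train track map. Suppose that $N$ satisfies $(*)$ and that finitely generated subgroups of $F=\pi_1\Gamma/N$ are separable. Then $r^*(A)>\sqrt\lambda$.
\end{lemma}

\begin{proof}
We may assume that $l\ge4\kappa$. Choose $j\geq1$ and a $\varphi^j$-invariant subgraph on which the edge transition matrix of $\varphi^j$ is primitive. In this proof, \emph{segments} are the subpaths of the paths $\varphi^{jk}(e)$, for oriented edges $e$ of this subgraph. By primitivity, a given segment or its reverse occurs in every sufficiently long segment.

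We first find a segment $\xi=xuyuz$ in which $x,u,y,z$ all have length at least $l$, the last edges of $x$ and $y$ differ, and the first edges of $y$ and $z$ differ. By compactness there is a uniformly recurrent bi-infinite path $\omega$ whose finite subpaths are segments. It is not periodic. If it were, every segment would run around one root-free loop, and $\varphi^j$ would send this loop to a proper power, which a homotopy equivalence cannot do.

Take two occurrences in $\omega$ of a path of length at least $l$, and extend them in both directions for as long as they agree. The process stops, since $\omega$ is uniformly recurrent and not periodic. We obtain subpaths $aub$ and $a'ub'$ of $\omega$, with edges $a\ne a'$ and $b\ne b'$. An occurrence of the first, followed much later by an occurrence of the second, gives $\xi$. Choose $l_1\ge l$ so that every segment of length at least $l_1$ contains $\xi$ or its reverse. Choose a multiple $p$ of $j$ with $\lambda^pl/2\ge l_1$.

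Fix an edge $e$ of the subgraph. A \emph{coil of level $k$}, for $k$ a multiple of $j$, is a finite directed graph $Y$ immersed in $\Gamma$, together with a lift of $\varphi^k(e)$ to $Y$, such that:
\begin{itemize}
\item after suppressing vertices of valence two, $Y$ has two vertices of valence one, all other vertices have valence three, and all edges have length at least $l$;
\item the lift is a directed path between the two vertices of valence one, and it covers $Y$.
\end{itemize}
The edges of a coil are segments. Its \emph{energy} is the integral over $Y$ of the square of the multiplicity of the lift. An interval is a coil of any large level. We claim that a coil of level $k$ gives one of level $k+p$ whose energy is larger by a factor of at least $\lambda^p(1+l/l_1)$.

Compose $Y\to\Gamma$ with $\varphi^p$. This multiplies lengths and energy by $\lambda^p$. At a trivalent vertex, two of the three turns are taken by the lift, so they remain immersed. The third is between two incoming or two outgoing edges. Fold these edges together as far as their images agree. By bounded cancellation this uses at most a quarter of each. Folding respects directions and adds multiplicities, so it does not decrease energy. The result is a coil of level $k+p$ whose edges have length at least $l_1$.

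Cut each edge into pieces of length between $l_1$ and $2l_1$. In each piece find a copy of $\xi$ or its reverse, and identify the two copies of $u$. By the choice of $\xi$, the result is again a coil. A piece of multiplicity $\mu$ had energy at most $2l_1\mu^2$, and gains at least $2l\mu^2$. This proves the claim.

By $(*)$, the universal cover of a coil $Y$ embeds in $\Gamma_N$. So $Y$ embeds in the quotient of $\Gamma_N$ by the image of $\pi_1Y$. By separability it embeds in the quotient by a finite index subgroup of $F$. In this finite cover, the lift of $\varphi^k(e)$ is a $1$-chain whose squared $\ell^2$-norm is at least a fixed multiple of the energy. This chain is the image of a unit vector under $A_k$, acting in the corresponding permutation representation. Hence $r^*(A)^{2p}\ge\lambda^p(1+l/l_1)$.
\end{proof}

\subsubsection{The collapsing lemma}

\begin{lemma}[The collapsing lemma]\label{collapse}
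Let $f\in\Aut(F_n)$ with $\lambda(f)>1$. For some $j\geq1$ there is an expanding train track map $\varphi$ with stretch factor $\lambda(f)^j$ and $\sigma(\varphi_*)\le\sigma(f)^j$.
\end{lemma}

\begin{proof}
After passing to a power, $f$ is represented by a relative train track map whose exponential strata have primitive transition matrices \cite{BH,BFH}. Some stratum $H$ has Perron--Frobenius eigenvalue $\lambda(f)$. Restrict to the component containing $H$ of the corresponding filtration element. This carries a free factor whose conjugacy class is invariant. By Lemma \ref{basic}, we may therefore assume that $H$ is the top stratum.

In the universal cover, collapse each component of the preimage of the lower strata. We obtain an $F_n$-tree $T$ with trivial edge stabilizers, and an $f$-equivariant map $\theta:T\to T$. By \cite[Lemma 5.8]{BH}, no edge of $H$ cancels when an iterated image of an edge of $H$ is tightened. So all the paths $\theta^k(e)$ are immersed in $T$. Every turn they take is an iterate, under the derivative $D\theta$, of a turn taken by some $\theta(e)$. There are finitely many orbits of the latter turns.

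Let $(d,d')$ represent one of these orbits. Suppose that $D\theta^i(d)$ and $D\theta^i(d')$ lie in the same $F_n$-orbit for some $i$, and take the least such $i$. Then $D\theta^i(d')=g\,D\theta^i(d)$ for a unique $g\ne1$. For all $i'\ge0$ we have
$$D\theta^{i+i'}(d')=f^{i'}(g)\,D\theta^{i+i'}(d).$$
Choose a characteristic subgroup $K$ of finite index containing none of these finitely many elements $g$. It contains none of the $f^{i'}(g)$, so no turn of any $\theta^k(e)$ degenerates in the finite graph $\Gamma=K\backslash T$.

The group $\pi_1\Gamma$ is a quotient of $K$, and the map $\varphi:\Gamma\to\Gamma$ induced by $\theta$ acts on it as $f$ does. So $\varphi_*$ is onto, and is an automorphism because free groups of finite rank are Hopfian. With the Perron--Frobenius edge lengths, $\varphi$ is an expanding train track map. The inequality follows from Lemma \ref{basic}.
\end{proof}

\subsubsection{The filling lemma}

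\begin{lemma}[The filling lemma]\label{fill}
For every expanding train track map there is an invariant normal subgroup $N$ satisfying $(*)$ such that $F=\pi_1\Gamma/N$ and $G=F\rtimes\BZ$ are both hyperbolic.
\end{lemma}

\begin{proof}
Let $H_1,\dots,H_q$ represent the conjugacy classes of nontrivial maximal polynomially growing subgroups for $\varphi_*$. They are finitely generated and form a malnormal family \cite[Proposition 1.4]{Lev}. The group $\pi_1\Gamma\rtimes\BZ$ is hyperbolic relative to their mapping tori $H_i\rtimes\BZ$ (Gautero--Lustig, Ghosh; see \cite[Theorem 4]{DL}).

Let $K$ be a characteristic finite index subgroup of $\pi_1\Gamma$, and let $N$ be the normal closure in $\pi_1\Gamma$ of the groups $H_i\cap K$. It is $\varphi_*$-invariant, so $G$ is the Dehn filling of $\pi_1\Gamma\rtimes\BZ$ along these groups. If $K$ avoids a certain finite set of nontrivial elements, then by \cite[Theorem 1.1]{Osin} the group $G$ is hyperbolic relative to the groups $(H_i/(H_i\cap K))\rtimes\BZ$. These are virtually cyclic, so $G$ is hyperbolic.

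Let $\Delta\to\Gamma$ be the disjoint union of the Stallings core graphs of the $H_i$. Let $\Delta'\to\Delta$ be the union of the finite regular covers given by the $H_i\cap K$. By malnormality, immersed paths with two different lifts to $\Delta$ have bounded length. Two lifts to $\Delta'$ with the same image in $\Delta$ differ by a deck transformation. The girth of $\Delta'$ can be made as large as we wish by the choice of $K$.

So we may assume that $\Delta'$, labeled by the edges of $\Gamma$, satisfies the graphical small cancellation condition $Gr'(1/6)$. The group it defines is the free product of $F$ with a free group. It follows that $F$ is hyperbolic and that Greendlinger's lemma holds; see \cite[Section 2]{Gru}. In particular, a nontrivial immersed path that closes up in $\Gamma_N$ has a subpath that lifts to at least a quarter of a simple cycle of $\Delta'$.

Put $l=2\kappa+1$. An immersed loop containing a leaf segment of length $l$ grows exponentially. Every immersed path in $\Delta$ extends to an immersed loop in $\Delta$, and such loops grow polynomially. So no leaf segment of length $l$ lifts to $\Delta$. A path as in $(*)$ therefore has no subpath of length $2l$ that lifts to $\Delta$. This gives $(*)$ once the girth is large.
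\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem \ref{formula}]
Fix $r>r(A)$ and a large $k$. Below, $C$ denotes constants independent of $k$.

The matrices $P(s,s',\psi,\varepsilon)$ form a bounded set. By the Berger--Wang theorem \cite{BeWa}, the joint spectral radius of a bounded set of matrices is the supremum of $\rho(P_1\cdots P_n)^{1/n}$ over all finite products. By Lemma \ref{cut}, this is less than $C_1r^k$. So there is a norm on the underlying vector space for which all these matrices have operator norm at most $C_1r^k$ \cite{RS}. Passing to an Auerbach basis of this norm, we find an invertible matrix $\Phi$ such that every entry of every matrix $\Phi P(s,s',\psi,\varepsilon)\Phi^{-1}$ has modulus at most $C_1r^k$.

Each such entry is a polynomial in $\varepsilon$ of degree at most $Ck$. Markov's inequality states that $\sup_{[0,1]}|q'|\le2(\deg q)^2\sup_{[0,1]}|q|$ for every polynomial $q$. Applying it $2\nu$ times, we see that the coefficient of $\varepsilon^{2\nu}$ in each entry has modulus at most $Ck^{4\nu}r^k$.

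The coefficient of $\varepsilon^{2\nu}$ in $\sum_{s,s'}w(s)^{-1}P(s,s',\psi,\varepsilon)$ is the matrix obtained by applying $\psi$ to the entries of $\CM$. The norm of an element $x\in\BC[G]$ is $\sup_\psi|\psi(x)|$. Thus every entry of $\Phi\CM\Phi^{-1}$ has norm at most $Ck^{4\nu}r^k$. The size of $\CM$ is independent of $k$, so Corollary \ref{factor} gives
$$r^*(A)^k\le Ck^{4\nu}r^k.$$
Take $k$-th roots, let $k\to\infty$, and then let $r$ decrease to $r(A)$.
\end{proof}

For the remaining proofs we use the theorem of Dahmani, Krishna and Mutanguha \cite{DKM}: if $F$ and $F\rtimes\BZ$ are hyperbolic, then $F\rtimes\BZ$ acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex. For surface groups this is due to Bergeron--Wise and Dufour, and for free groups to Hagen--Wise. Moreover, such an $F$ is virtually a free product of free groups and closed surface groups \cite[Section 5]{DKM}. Its finitely generated subgroups are therefore separable \cite{Hall,Sco,Bur}.

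\begin{proof}[Proof of Theorem \ref{free}]
Take $\varphi$ and $j$ from Lemma \ref{collapse} and $N$ from Lemma \ref{fill}, and let $A$ be the resulting Magnus matrix. By Lemma \ref{special}, Theorem \ref{formula} and Lemma \ref{coil},
$$\sigma(f)^j\ge\sigma(\varphi_*)\ge r(A)=r^*(A)>\lambda(f)^{j/2}.$$
Now apply Lemma \ref{basic}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{surfaces}]
By Lemma \ref{basic}(1), it suffices to show that $\sigma(f)>\sqrt{\lambda(f)}$. For the torus, $\sigma(f)=\lambda(f)$. If $\Sigma$ has boundary, Theorem \ref{free} applies. If $\Sigma$ is closed and $f$ is reducible, some power $f^j$ preserves an essential subsurface with boundary on which it is pseudo-Anosov with dilatation $\lambda(f)^j$. Apply Theorem \ref{free} to this subsurface and use Lemma \ref{basic}.

There remains the case of a pseudo-Anosov map of a closed surface of genus at least two. Take an invariant generic train track $\Gamma$ with primitive incidence matrix, whose complementary regions are discs with at least three cusps, one for each singularity \cite{PP}. The carrying map gives an expanding train track map $\varphi$ with stretch factor $\lambda(f)$, whose leaf segments are smooth. Let $N$ be the kernel of $\pi_1\Gamma\to\pi_1\Sigma$, so that $\Gamma_N$ is the preimage of $\Gamma$ in the universal cover of $\Sigma$.

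We check $(*)$ with $l$ greater than the perimeter of every complementary region. If it fails, then by passing to a subpath we find a simple closed curve in $\Gamma_N$ made of $n$ leaf segments, all but the first and last of length at least $l$. This curve has at most $n$ cusps. It bounds a disc made of $q\ge1$ complementary regions, each of index at most $-1/2$. Additivity of the index gives $1-n/2\le-q/2$, so $q\le n-2$. The length of the curve is then less than $ql\le(n-2)l$, a contradiction.

The group $G$ is hyperbolic by Thurston's theorem \cite{Thu}. By Lemma \ref{special}, Theorem \ref{formula} and Lemma \ref{coil}, we get $\sigma(f)\ge r(A)=r^*(A)>\sqrt{\lambda(f)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
In the surface case take $\varphi$ and $N$ as in the preceding proof. In the free case represent $f$ on a rose and let $N$ be trivial; then $G$ is hyperbolic by Brinkmann's theorem \cite{Bri}. In both cases $r^*(A)=r(A)\le\sigma(f)$, and $1\le\sigma(f)\le\eta(f)$. So it suffices to prove that $\eta(f)\le\max(1,r^*(A))$.

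By a theorem of Lubotzky and Shalom \cite{LS}, free groups and surface groups have property FD: every unitary representation is weakly contained in the family of finite image ones. Hence $\|\pi(A_i)\|\le\|A^i\|$ for every unitary representation $\pi$ of $F$.

Consider an affine isometric action of $F$ with $\|s\cdot0\|\le1$ for all $s\in S$. After complexifying, its linear part $\pi$ is unitary. Map the vertices of $\Gamma_N$ equivariantly to the Hilbert space, sending a fixed set of orbit representatives, including a base vertex $v$, to $0$. The displacement along each edge is bounded independently of the action. By the definition of $A_i$, the displacement along $\widetilde\varphi^i(e)$ is then at most $C\|A^i\|$ for every edge $e$, with $C$ independent of $i$ and of the action.

Fix edge paths $\beta$ from $v$ to $\widetilde\varphi(v)$ and $\gamma_s$ from $v$ to $sv$. The path $\beta_k=\beta\,\widetilde\varphi(\beta)\cdots\widetilde\varphi^{k-1}(\beta)$ joins $v$ to $\widetilde\varphi^k(v)$. Following $\beta_k$, then $\widetilde\varphi^k(\gamma_s)$, and then the reverse of $f^k(s)\beta_k$ takes us from $v$ to $f^k(s)v$. Therefore
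$$|f^k(s)|_{\mathcal H}\le C'\sum_{i=0}^k\|A^i\|,$$
with $C'$ independent of $k$. Taking $k$-th roots completes the proof.
\end{proof}

\end{document}
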